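\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\mathrm{Tot.Var.}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[BV and SBV regularity for the $p$-system with large data]{BV and SBV Regularity for the $p$-System with Large Data, away from the Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Isentropic gas dynamics; large data; front tracking; decay estimates; SBV regularity.}

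\begin{document}

\begin{abstract}
We prove that for the system of isentropic gas dynamics
\[
v_t-u_x=0,\qquad u_t+p(v)_x=0,\qquad p'<0<p'',
\]
the total variation of front-tracking solutions, and of their limits, cannot blow up while their states remain in a compact set $K$ away from the vacuum. No smallness is assumed. The total variation is amplified at most by a factor depending on $K$, it decays locally as in the theorem of Glimm and Lax, and the limit entropy solutions are in SBV except at countably many times.

The proof rests on the monotonicity of the Riemann invariants along characteristics, and on an induction on their maximal values. The main estimate says that strong shocks moving away from a given point occur only at a bounded number of scales in the past of that point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with large solutions of the equations of isentropic gas dynamics in Lagrangian coordinates,
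\begin{equation}\label{E:p}
\begin{cases}
v_t-u_x=0,\\ u_t+p(v)_x=0,
\end{cases}
\qquad U=(v,u),\quad U(t=0)=\bar U .
\end{equation}
Here $v>0$ is the specific volume, $u$ is the velocity, and $p$ is smooth with $p'<0<p''$. Both characteristic fields are then genuinely nonlinear.

For small data the regularizing effect of the nonlinearity is well understood. Glimm and Lax~\cite{GL} (see also~\cite{BCM}) showed that data of small oscillation generate solutions with
\begin{equation}\label{E:GL}
\TV\big(U(t);[a,b]\big)\le C\Big(1+\frac{b-a}{t}\Big).
\end{equation}
Extending the scalar result of~\cite{AdL}, Bianchini and Caravenna~\cite{BC} proved that a solution of small total variation has no Cantor part in its derivative, except at countably many times. Their theorem has been extended to general fluxes and to balance laws~\cite{BY,ACM}, always for small total variation. The proofs rely on the Glimm functional.

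For large data even the $\BV$ bound is a long-standing problem, see~\cite{BCZ2,Br2}. Uniform bounds are known for the isothermal gas~\cite{Ni}, for nearly isothermal gases~\cite{NS}, and under structural conditions on the pressure or on the data~\cite{Ba,DP1,SJ}. In general, compensated compactness~\cite{DP3} gives only bounded solutions. The problem splits into two questions: whether the density stays positive, and whether the total variation stays bounded as long as it does. We answer the second one.

The closest earlier results are those of Bressan, Chen and Zhang. In~\cite{BCZ1,BCZZ} front-tracking approximations are built whose density is uniformly positive and whose total variation is unbounded. Their wave strengths are exact, and only their speeds are wrong. Hence a functional which sees only the order and the strengths of the waves cannot give a $\BV$ bound. In~\cite{BCZ2} it is shown that a blow-up requires infinitely many large shocks near one point, and approximate solutions are built which blow up although their rarefactions decay at the natural rate. Weak solutions which blow up, but do not satisfy the entropy inequality, are constructed in~\cite{Kr}.

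We show that there is no blow-up when the speeds are accurate. The $\nu$-solutions in the statement are front-tracking approximations with exact Riemann solver, rarefaction fronts of size $O(\nu)$ and errors $O(\sqrt\nu)$ in the speeds (Definition~\ref{D:ft}).

\begin{theorem}\label{T:main}
For every compact set $K\subset(0,\infty)\times\R$ there is a constant $C$ with the following property. Let $\bar U_n$ be step functions with $m_n$ jumps which converge to $\bar U$ in $L^1_\loc$. Let $U_n$ be the corresponding $\nu_n$-solutions, with $(1+m_n)\sqrt{\nu_n}\to0$. Assume that they produce no state outside $K$ before time $T\in(0,\infty]$.

Then $U_n$ is defined on $[0,T)$ for large $n$, and a subsequence converges to an entropy solution $U$ of~\eqref{E:p} such that
\begin{enumerate}
\item the decay estimate~\eqref{E:GL} holds for all $0<t<T$ and $a<b$;
\item $\TV\,U(t)\le C\liminf_n\TV\,\bar U_n$ for all $0<t<T$;
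\item $U(t)\in\SBV_\loc(\R)$ for all $t\in(0,T)$ outside a countable set.
\end{enumerate}
\end{theorem}

For $p(v)=v^{-\gamma}$, $\gamma\ge1$, and bounded data, the maximum principle for the Riemann invariants reduces the hypothesis to an upper bound on $v$. Thus the approach to the vacuum is the only obstruction to the global existence of $\BV$ solutions. We do not prove a lower bound on the density: it is assumed, and it is assumed for the approximations. The constant $C$ is obtained by compactness and is not explicit.

The idea is the following. Total variation is produced when waves are reflected by strong shocks. A cascade of reflections converging to a point $P$ needs, at infinitely many scales, strong shocks which move away from $P$. A $1$-shock moving away from $P$ to the left should cross the $2$-characteristic which reaches $P$. Each crossing lowers the Riemann invariant carried by this characteristic by a definite amount, so there can be only finitely many.

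The difficulty is that the shock may disappear first. Merging $2$-shocks emit a centered $1$-rarefaction which can cancel it, and the cancellation produces in turn new compressive $2$-waves. We prove that this cycle cannot sustain itself. Near a characteristic which carries the maximal value of the invariant all waves are weak, and there the cycle loses more than it gains. As a result the invariant is constant in a region adjacent to this characteristic. The region expands until it meets a $2$-shock, beyond which the invariant is strictly smaller. An induction on the maximal values of the invariants closes the argument.

Several tools are classical. Exponentials of the Riemann invariants were used to measure waves by DiPerna~\cite{DP1}. The derivation of~\eqref{E:GL} from the spreading of rarefactions, when the shocks are weak, follows~\cite{GL,BCM}. Backward characteristics are used as in Dafermos~\cite{Da}, and the relative entropy inequality at a shock comes from~\cite{DP2,LV}. Wave balances in regions bounded by characteristics are taken from~\cite{GL,BC}. We also use the recent Liouville and trace theorems of~\cite{AMT,Ta}.

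\subsection{Structure of the paper}

Section~\ref{S:prel} contains the notation, the interaction estimates, the definition of the approximations and the results which we quote.

In Section~\ref{S:arg} we state the main estimate (Theorem~\ref{T:active}) and deduce Theorem~\ref{T:main} from it.

Section~\ref{S:ft} collects the estimates on front-tracking solutions. They give $\BV$ bounds wherever one family has only weak shocks.

Section~\ref{S:lim} studies limits of approximations, with no uniform $\BV$ bound assumed. Its main result is that all waves are weak next to a characteristic carrying the maximal value of a Riemann invariant (Proposition~\ref{P:key}).

The main estimate is proved in Section~\ref{S:main}.

\section{General preliminary notions}\label{S:prel}

\subsection{Elementary waves}

Set $c=\sqrt{-p'}$, let $h'(v)=-c(v)$, and introduce the Riemann invariants
\[
r=h+u,\qquad s=h-u .
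\]
Smooth solutions satisfy $r_t+cr_x=0$ and $s_t-cs_x=0$, and $c$ is an increasing function of $r+s$. The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two families, and $r$ with $s$. Every statement below is used together with its mirror image.

We may assume that $K$ is a rectangle. After changing $p$ away from $K$, we may also assume that $h$ is onto $\R$, so that every Riemann problem is solvable. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $p$ and $K$, and $A\simeq B$ if also $B\lesssim A$. We put
\[
c_*=\min_Kc,\qquad c_0=c_*/4,\qquad\Lambda=2+2\max_Kc .
\]

A wave with left and right states $U^-,U^+$ has size $\alpha=r^+-r^-$ if it belongs to the second family, and $\beta=s^--s^+$ if it belongs to the first. Its \emph{strength} is the absolute value of its size. Rarefactions have positive size. Shocks have negative size and satisfy $[u]=-\sqrt{-[p][v]}$. The other invariant changes by
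\begin{equation}\label{E:D}
s^-=s^+-D(\alpha)\quad\text{at a $2$-wave},\qquad r^+=r^--D(\beta)\quad\text{at a $1$-wave}.
\end{equation}
Here $D=0$ for a rarefaction, and $D=|[u]|-|[h]|$ for a shock. Since $[u]^2-[h]^2=\frac12\iint(c(v)-c(v'))^2dv\,dv'$, a shock of size $\sigma$ has $D\simeq|\sigma|^3$.

\begin{lemma}\label{L:int}
Consider an interaction with states in $K$ and outgoing waves $\beta',\alpha'$.
\begin{enumerate}
\item If the incoming waves are a $2$-wave $\alpha$ and a $1$-wave $\beta$, then $\alpha'/\alpha\simeq1$, $\beta'/\beta\simeq1$ and
\[
|\alpha'-\alpha|=|D(\beta')-D(\beta)|\lesssim|\alpha|\min\{D(\beta),D(\beta')\}.
\]
\item If they are two $2$-waves $\alpha_1,\alpha_2$, then $\alpha'=\alpha_1+\alpha_2+D(\beta')$ and $|\beta'|\lesssim|\alpha_1\alpha_2|(|\alpha_1|+|\alpha_2|)$. If both are shocks, then $\beta'\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identities follow from~\eqref{E:D}. The middle state of a Riemann problem solves $u^--u^+=\phi(h,h^-)+\phi(h,h^+)$, where $\phi(h,h_0)$ equals $h-h_0$ for $h\le h_0$ and $\sqrt{-[p][v]}$ for $h>h_0$. The function $\phi$ is locally $C^{2,1}$, with $\partial_1\phi>0>\partial_2\phi$. So the outgoing sizes are $C^{2,1}$ functions of the incoming ones.

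In case (1), $\beta'$ vanishes with $\beta$, and $\partial\beta'/\partial\beta>0$ by the monotonicity of $\phi$. Hence $\beta'/\beta\simeq1$ and $\partial_\alpha\beta'=O(\beta)$, which gives $\partial_\alpha D(\beta')=O(\beta^3)$. In case (2) the bound on $\beta'$ is the standard one~\cite[Chapter~7]{Br}. For two shocks, the Cauchy--Schwarz inequality gives $u^--u^+\le\phi(h^-,h^+)$. Hence $h\le h^-$, that is $\beta'\ge0$.
\end{proof}

\subsection{Front-tracking solutions}

\begin{definition}\label{D:ft}
A \emph{$\nu$-solution} is a piecewise constant function, with finitely many fronts and interactions on compact time intervals, built as follows. All Riemann problems are solved with the exact states.
\begin{itemize}
\item[-] An outgoing wave whose family is present among the incoming ones is a single front. It \emph{continues} the incoming fronts of the same family and sign.
\item[-] Any other outgoing wave is \emph{born} at the interaction. Rarefactions which are born, or which issue from $t=0$, are split into fronts of strength at most $\nu$.
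\item[-] A $2$-rarefaction front has speed $c(U^+)+\sqrt\nu$, and a $1$-rarefaction front has speed $-c(U^-)-\sqrt\nu$.
\item[-] A shock of size $\sigma$ has the Rankine--Hugoniot speed, up to a change of at most $\nu|\sigma|$ which prevents three fronts from meeting.
\end{itemize}
Its \emph{error} is $\sqrt\nu\,(1+\sup_t\TV\,U(t))$. A sequence of $\nu_n$-solutions is \emph{admissible} if it takes values in $K$ and its errors tend to zero.
\end{definition}

The shift by $\sqrt\nu$ makes oscillations of amplitude $\nu$ cancel, instead of travelling in parallel forever. From now on all $\nu$-solutions take values in $K$ and have small error. Admissibility is preserved by translations and dilations of the $(t,x)$-plane, even if they depend on $n$. We pass to subsequences freely and often omit $n$. The symbol $o(1)$ refers to $n\to\infty$.

\subsection{Entropies and quoted results}

An entropy pair $(\eta,q)$ solves $q_r=c\eta_r$, $q_s=-c\eta_s$. Its production at a front of size $\sigma$ is $[q]-\dot x[\eta]$. Up to an error $O(\sqrt\nu|\sigma|)$, this is zero at a rarefaction front and $O(|\sigma|^3)$ at a shock. For the energy $E=u^2/2-\int p$, with flux $pu$, it is comparable to $-|\sigma|^3$ at a shock. Therefore, along an admissible sequence, the \emph{dissipation} $\sum_{\text{shocks}}|\sigma|^3dt$ and all entropy productions are locally bounded measures.

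\begin{theorem}\label{T:quoted}
The following hold for functions with values in $K$.
\begin{enumerate}
\item \cite{DP3} A sequence whose entropy productions are locally bounded measures is precompact in $L^1_\loc$.
\item \cite[Theorem~1.2]{AMT} A weak solution of~\eqref{E:p} on $\R^2$ which conserves all entropies is constant.
\item \cite{Ta} Let $V$ be a weak solution whose entropy productions are Radon measures, and let $x=g(t)$ be a Lipschitz curve. For a.e.\ $t$, $V$ has an approximate limit at $(t,g(t))$ from each side of the curve.
\item \cite{BC} The semigroup solution with data of small total variation is in $\SBV(\R)$ except at countably many times.
\end{enumerate}
\end{theorem}

By (1), an admissible sequence has a subsequence converging to an entropy solution $V$. By a diagonal argument, the blow-ups of $V$ are again limits of admissible sequences.

\section{Main BV and SBV regularity argument}\label{S:arg}

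A front is \emph{strong} if its strength exceeds a small constant $\delta_0$, which is fixed in Section~\ref{S:ft}. For $P=(\bar t,\bar x)$ consider the backward boxes
\[
Q(P,\rho)=\{\bar t-\rho\le t<\bar t,\ |x-\bar x|\le\Lambda\rho\},\qquad Q_k=Q(0,2^{-k}).
\]

\begin{definition}\label{D:active}
The scale $k\in\mathbb Z$ is \emph{active} in a set $\Omega$ if $\Omega\cap(Q_k\setminus Q_{k+1})$ contains a point of a strong $1$-front with $x\le c_0|t|$, or a point of a strong $2$-front with $x\ge-c_0|t|$. If $\Omega$ is not mentioned, it is the whole plane. Active scales at a vertex other than the origin are defined by translation.
\end{definition}

The proof of the following estimate is postponed to Section~\ref{S:main}.

\begin{theorem}\label{T:active}
There are $N$ and $\varepsilon_0>0$, depending only on $p$ and $K$, such that a $\nu$-solution on $[-2^{-k_0},0)\times\R$ with values in $K$ and error at most $\varepsilon_0$ has at most $N$ active scales $k\ge k_0$.
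\end{theorem}

We deduce Theorem~\ref{T:main} from it, using some lemmas of Sections~\ref{S:ft} and~\ref{S:lim}, which do not depend on this section. The two main ones bound the total variation in a box where one family has no strong front (Lemma~\ref{L:weak}), and in any range of consecutive inactive scales, however long (Lemma~\ref{L:tame}).

\begin{corollary}\label{C:bv}
Let $\bar U$ have $m$ jumps and let $(1+m)\sqrt\nu$ be small. The $\nu$-solution is defined as long as its states remain in $K$. It satisfies~\eqref{E:GL} and $\TV\,U(t)\lesssim\TV\,\bar U$.
\end{corollary}

\begin{proof}
\step{1) Decay.} Suppose that the error is at most $\varepsilon_0$ up to a time $t$ which is not an interaction time. For $\rho\le t/8$ let $n(x,\rho)\le N$ be the number of active scales at the vertex $(t,x)$ with $2^{-k}\le8\rho$. We show by induction on $j$ that $\TV(U(t);I)\le C_j$ whenever $I$ is a closed interval with $|I|\le\Lambda\rho$ and $n(\cdot,\rho)\le j$ on $I$. The case $j=N$ gives~\eqref{E:GL}.

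Let $\rho(x)$ be the infimum of the sizes of the boxes at $(t,x)$ which contain strong fronts of both families, truncated at $\rho$. Let $x_0$ minimize it on $I$. By Lemma~\ref{L:weak}, the variation on $I\cap\{|x-x_0|\le100\Lambda\rho(x_0)\}$ is bounded. Apply Lemma~\ref{L:tame} at the vertex $(t,x_0)$ to each range of inactive scales. What remains of $I$ consists of $O(j+1)$ sets
\[
\{x\in I:\ \Lambda\rho'\le|x-x_0|\le2\Lambda\rho'\},\qquad\rho'\ge50\rho(x_0).
\]
There are strong fronts of both families near $(t,x_0)$. So each point $x$ of such a set has an active scale comparable to $\rho'$, and $n(x,\rho'/100)\le j-1$. If $j=0$ these sets are therefore empty. Otherwise they are covered by boundedly many intervals to which the inductive hypothesis applies.

\step{2) Global bounds.} The solution is locally constant outside the $m$ cones of speed $\Lambda$ issuing from the initial jumps. Thus~\eqref{E:GL} gives $\TV\,U(t)\lesssim m$. At an interaction time the total variation changes by a bounded factor, so the error never exceeds $\varepsilon_0$.

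If $\TV\,\bar U$ is small, the linear bound follows from Lemma~\ref{L:stab}. Otherwise cut $\R$ at $O(\TV\,\bar U)$ points into open intervals on which $\bar U$ has small variation. Use Lemma~\ref{L:stab} in their triangles of determinacy, and~\eqref{E:GL} in the cones issuing from the cuts.

\step{3) Finitely many interactions.} Suppose that interactions accumulate for the first time at $T$. Each vertex $(T,x)$ has finitely many active scales. By Lemma~\ref{L:tame} and compactness, the waves born before $T$ have finite total strength. Only finitely many of them are split, so the number of fronts is eventually nonincreasing, and then constant. From then on each interaction has one outgoing front of each family.

Number the fronts from left to right, and take a maximal block in which consecutive fronts interact infinitely often. All of them tend to the same point as $t\to T$. But the first one eventually interacts only on its right, so it remains a $1$-front. Likewise the last one remains a $2$-front. These two move apart, a contradiction.
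\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Convergence and statements (1), (2) follow from Corollary~\ref{C:bv} and Helly's theorem. To prove (3), let $P=(t,x)$ be a point with $0<t<T$ such that $U(t)$ is continuous at $x$, and let $V$ be a blow-up of $U$ at $P$. By~\eqref{E:GL}, $V$ has bounded variation on $\R$, uniformly in time. It is constant at time $0$, hence at later times by the energy inequality.

Along a subsequence, each of the at most $N$ active scales of $U_n$ at $P$ either stays bounded or tends to infinity. By Lemma~\ref{L:tame}, the strengths of the born waves define in the limit a finite measure on a punctured backward neighborhood of $P$. Its mass on small neighborhoods tends to zero. Lemma~\ref{L:spread}, applied with an age $\tau$ much larger than the blow-up scale, then shows that the rarefactions disappear in the blow-up at negative times.

Since $u$ decreases across shocks, the velocity of $V$ is nonincreasing in $x$. Its limits as $x\to\pm\infty$ do not depend on time, so they are equal. Thus the velocity is constant, and so is $V$.

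By Lemma~\ref{L:unif}, the functions $U_n$ have small oscillation near $P$. By Lemmas~\ref{L:bal}--\ref{L:weak} they have small total variation in a small trapezoid around $P$. There they converge to the semigroup solution~\cite[Chapters~7--8]{Br}, and Theorem~\ref{T:quoted}(4) applies. Countably many open trapezoids cover all such points $P$. At each time the remaining points are countable, so they carry no Cantor part.
\end{proof}

\section{Estimates on front-tracking solutions}\label{S:ft}

\subsection{Wave balances}

Fix a large constant $\kappa$. The \emph{weight} of a $2$-front is $|e^{\kappa r^+}-e^{\kappa r^-}|$, and that of a $1$-front is $|e^{\kappa s^+}-e^{\kappa s^-}|$. Weights are comparable to strengths. By Lemma~\ref{L:int} they behave as follows.
\begin{itemize}
\item[-] At a crossing they do not increase. Indeed both $r^\pm$ decrease by at least $m=\min\{D(\beta),D(\beta')\}$, while $|\alpha|$ grows at most by a factor $1+Cm\le e^{\kappa m}$.
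\item[-] When two shocks merge, their weights add up.
\item[-] When a shock meets a small rarefaction front of its family, let $m$ be the smaller strength. Then $D(\beta')\lesssim m^3$. So the total weight of the family decreases by at least $m/C$, and the outgoing front is lighter than the one it continues.
\end{itemize}
In particular, by induction, rarefaction fronts have strength $O(\nu)$. We can think of the weights as made of particles which are created at $t=0$ or at births, follow the fronts, and may disappear.

For a region $\D$, let $B_i$ be the total strength of the $i$-fronts born in $\D$. The \emph{mass} $M_i$ is $B_i$ plus the total strength of the $i$-fronts entering $\D$, and $M=M_1+M_2$. Let $a_i$ be the largest strength of an $i$-front in $\D$. Counting particles, we see that the $i$-fronts on a time section of $\D$ have total strength $O(M_i)$. The same is true for those which meet a curve moving in the opposite direction. Also, $\sum|\alpha\beta|\lesssim M_1M_2$, the sum being over the crossings in $\D$.

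\begin{lemma}\label{L:bal}
In every region, $B_1\lesssim a_2^2M_2$ and $B_2\lesssim a_1^2M_1$. In particular, if $\delta_0$ is small and one family has no strong front, then $M$ is at most a constant times the total entering strength.
\end{lemma}

\begin{proof}
A cancellation of an amount $m$ of $2$-waves produces a $1$-wave of strength $O(a_2^2m)$, and these amounts add up to $O(M_2)$. A merging produces strength $O(a_2|\alpha_1\alpha_2|)$, and increases the sum of the squared weights of the $2$-fronts by at least $|\alpha_1\alpha_2|/C$. This sum decreases only when weight is lost or leaves the region, hence by $O(a_2M_2)$ in total. It vanishes in the end, so its total increase is $O(a_2M_2)$ too.
\end{proof}

\subsection{Characteristics and domains}

A \emph{$2$-characteristic} is drawn backward in time, with speed $c(U)$ where $U$ is locally constant. It crosses the $1$-fronts. By the Lax inequalities it does not run into a $2$-shock. It can reach a $2$-rarefaction front only from the left, and then it slides along the left side of that front. If it reaches an interaction point, it continues in the state on the left of the incoming fronts.

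By~\eqref{E:D}, the value of $r$ along a $2$-characteristic changes only where it meets a $1$-shock, and it is \emph{nonincreasing in time}. More precisely, for $t_1<t_2$,
\begin{equation}\label{E:loss}
\sum_{\text{$1$-shocks arriving}}|\beta|^3\ \lesssim\ r(t_1)-r(t_2)\ \lesssim\sum_{\text{$1$-shocks leaving}}|\beta|^3\ \lesssim\ a_1^2M_1 .
\end{equation}

A \emph{forward $2$-path} moves forward in time with speed $c(U)$ until it meets a $2$-front, and then follows it. At an interaction it follows the rightmost outgoing $2$-front, if there is one. A \emph{$2$-barrier} is a $2$-characteristic, a forward $2$-path, or the first followed by the second. Neither $2$-fronts nor $2$-characteristics cross a $2$-barrier.

A front along which a $2$-characteristic slides is counted on its right. The front carried by a forward path is counted on neither side. When a region is bounded by a characteristic, the interactions on that curve are counted in the region. This changes $a_1,a_2$ at most by a bounded factor and by $O(\nu)$.

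A \emph{domain} is the part of a time strip on the right of a $2$-barrier and on the left of a $1$-barrier. Either barrier may be absent. Fronts and characteristics enter a domain only through its base. This remains true if we intersect it with a trapezoid whose sides have speeds $\Lambda$ and $-\Lambda$. In particular the suprema of $r$ and $s$ on the time sections are nonincreasing.

\subsection{Spreading of rarefactions}

Let $b=c+\sqrt\nu$ and $\omega=c^{-1/2}e^{-\kappa r}$. For two curves $z_1<z_2$, the weighted width $W=\int_{z_1}^{z_2}\omega\,dx\simeq z_2-z_1$ satisfies
\begin{equation}\label{E:W}
\dot W=\big(\omega(\dot z_2-b)\big)(z_2-)-\big(\omega(\dot z_1-b)\big)(z_1+)+\sum\pi,\qquad\pi=[\omega(b-\dot x)],
\end{equation}
where the sum is over the fronts between the curves. If $\kappa$ is large, then
\begin{equation}\label{E:pi}
\pi\ge-C\sqrt\nu|\beta|\ \text{ at $1$-fronts},\qquad\pi=\omega c_r\alpha+O(\alpha^2+\sqrt\nu|\alpha|)\ \text{ at $2$-fronts}.
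\end{equation}
Indeed, a $1$-shock has speed $-\sqrt{c^+c^-}+O(\beta^2+\nu|\beta|)$, and
\[
[c^{-1/2}(c-\dot x)]=[\sqrt c\,]\Big(1+\frac{\dot x}{\sqrt{c^+c^-}}\Big).
\]
The resulting term $O(|\beta|^3)$ is dominated by the factor $e^{\kappa D(\beta)}$. The other cases are immediate. For the weight $\tilde\omega=c^{-1/2}e^{\kappa r}$ one has instead $\pi\le C\sqrt\nu|\beta|$ at $1$-fronts.

\begin{lemma}\label{L:spread}
Consider $2$-rarefaction fronts which exist throughout $[t-\tau,t]$ and lie in an interval $I$ at time $t$. Let $M$ be the mass of the region between them, and let $\sqrt\nu M$ be small. Their total strength at time $t$ is at most $C|I|/\tau+C\nu^{1/4}(1+M)$.
\end{lemma}

\begin{proof}
Call the gap between two consecutive such fronts good if its $2$-mass is at most $\nu^{3/4}$. There are $O(M\nu^{-3/4})$ other gaps, and their right ends have total strength $O(M\nu^{1/4})$. So it suffices to show that a good gap $z_1<z_2$ has final width $\gtrsim\alpha\tau$, where $\alpha$ is the final strength of $z_2$.

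Let $w$ be the maximal width of the gap. A $1$-front crosses it in time $O(w)$. Hence the terms $\sqrt\nu|\beta|$ in~\eqref{E:pi} have time integral $O(\sqrt\nu Mw)$. The boundary term at $z_1$ in~\eqref{E:W} vanishes.

A $2$-shock in the gap has speed at most $b-\sqrt\nu/2$. Apply~\eqref{E:W} with the weight $\tilde\omega$ between $z_1$ and this shock. Since $\nu^{3/4}\ll\sqrt\nu$, the shock can be continued only for a time $O(w/\sqrt\nu)$. Thus the total strength of the $2$-shocks in the gap has time integral $O(\nu^{1/4}w)$.

Now apply~\eqref{E:W} to the whole gap. The boundary term at $z_2$ is at least $\alpha/C$, so
\[
W(t)\ge W(t')+\alpha(t-t')/C-C(\nu^{1/4}+\sqrt\nu M)w,\qquad t-\tau\le t'\le t .
\]
Taking for $t'$ a time of maximal width gives $w\lesssim W(t)$. Taking $t'=t-\tau$ gives the claim.
\end{proof}

\subsection{Regions with weak shocks}

The constant $\delta_0$ is chosen so small that Lemmas~\ref{L:bal}, \ref{L:weak} and~\ref{L:tame} hold.

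\begin{lemma}\label{L:weak}
Let $\Omega$ be a domain. If one family has no strong front in $\Omega\cap Q(P,\rho)$, then $\Omega\cap Q(P,\rho/2)$ has mass $O(1)$.
\end{lemma}

\begin{proof}
Let $\rho=1$, and let the $1$-fronts be weak. Let $V_i(t,I)$ be the total strength of the $i$-fronts in $\Omega\cap(\{t\}\times I)$, and put $F=V_2+\delta_0V_1$. Consider the trapezoid with top $\{t\}\times I$ and base $\{t-\tau\}\times I'$. In its intersection with $\Omega$, Lemma~\ref{L:bal} gives $M_2+\delta_0M_1\lesssim F(t-\tau,I')$, and then $B_2+\delta_0B_1\lesssim\delta_0F(t-\tau,I')$.

From left to right, $r$ increases only at $2$-rarefactions. So $V_2$ is at most $O(1)$ plus twice the strength of the $2$-rarefactions, and similarly for $V_1$. The rarefactions on the top are either born in the trapezoid or estimated by Lemma~\ref{L:spread}. Hence, for small $\delta_0$ and $\nu$,
\[
F(t,I)\le C(1+|I|/\tau)+\tfrac14F(t-\tau,I').
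\]
We iterate with $\tau=2^{-j}/16$, $j\ge1$. Since $F$ is bounded for each given $\nu$-solution, we get $F\lesssim1$ on the time sections of $Q(P,3/4)$. Lemma~\ref{L:bal} then bounds the mass.
\end{proof}

\begin{lemma}\label{L:stab}
Suppose that fronts and characteristics enter a region $\D$ only through a part of its boundary where $|U-\bar U|\le\delta$, for a constant state $\bar U$. Let the total entering strength be at most $V_0$. If $\delta$ is small, depending on $V_0$, then $|U-\bar U|\lesssim\delta$ in $\D$ and $M\lesssim V_0$.
\end{lemma}

\begin{proof}
As long as all strengths are at most $C_1\delta$, we have $M\lesssim V_0$. By~\eqref{E:loss} the invariants lose at most $CV_0C_1^2\delta^2\le\delta$ along characteristics. So $|U-\bar U|\le C\delta$ with $C$ independent of $C_1$. If $C_1$ is large, the next interaction again produces strengths at most $C_1\delta$.
\end{proof}

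\begin{lemma}\label{L:tame}
Let $\Omega$ be a domain.
\begin{enumerate}
\item If no scale in $[k_1,k_2]$ is active in $\Omega$, then $\Omega\cap(Q_{k_1+3}\setminus Q_{k_2})$ has mass $O(1)$.
\item Let $\sigma_k$ be the largest strength of a $1$-front in $\Omega\cap(Q_k\setminus Q_{k+1})\cap\{-\Lambda|t|\le x\le0\}$. Then $\sum\sigma_k\lesssim1+j$ over any interval of scales of which $j$ are active.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the trapezoid which has the same top and height as $Q_{k_1+3}$, and intersect it with $\Omega$. Remove the set $\{t\ge-\varrho,\ |x|\le\Lambda(2\varrho+t)\}$, where $\varrho=2^{-k_2-1}$. Fronts enter the remaining region only through its base, where their total strength is $O(1)$ by Lemma~\ref{L:weak}. Let $M$ be its mass, and divide it along $x=0$.

In the left half the $1$-fronts are weak, and $2$-fronts enter only through the base. By Lemma~\ref{L:bal} its $2$-mass is at most $C+C\delta_0^2M$. The strength of all the waves born there then has a bound of the same form. The right half is symmetric. Thus $M\le C+C\delta_0^2M$, which gives (1).

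A $1$-front remains in the sector $\{-\Lambda|t|\le x\le0\}$ for a bounded number of scales. So by (1) each range of inactive scales contributes $O(1)$ to the sum in (2).
\end{proof}

\section{Limits of front-tracking solutions}\label{S:lim}

In this section $U_n$ is an admissible sequence which converges to $V$ in $L^1_\loc$.

\subsection{Uniform convergence}

\begin{lemma}\label{L:unif}
Let $O$ be an open set and $\bar U$ a constant state.
\begin{enumerate}
\item If $V=\bar U$ on $O$, then $U_n\to\bar U$ locally uniformly on $O$.
\item Let $\Gamma_n\to\Gamma$ be forward $2$-paths crossing $O$. On their right, assume that there is no strong $1$-front and that $U_n(t,\Gamma_n(t)+)\to U^+$ uniformly. On their left, assume that $V=\bar U$ and $r_n\le\bar r+o(1)$, where $\bar r>r^+$. Then $U_n\to\bar U$ on the left of $\Gamma_n$, locally uniformly in $O$ and up to $\Gamma_n$.
\end{enumerate}
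\end{lemma}

\begin{proof}
We prove (2); for (1), omit $\Gamma_n$. Let $\tilde U_n$ equal $U_n$ on the left of $\Gamma_n$ and $\bar U$ on its right.

\step{1) A measure which tends to zero.} By conservation, $\Gamma$ has the speed of the shock $(\bar U,U^+)$. Up to $o(1)$, the left trace on $\Gamma_n$ lies on the $2$-shock curve of $U^+$, along which $r$ and the speed both increase. So $\dot\Gamma_n\le\dot\Gamma+o(1)$. As $\Gamma_n\to\Gamma$, the left trace tends to $\bar U$ in measure.

Let $\mu_n$ be the dissipation on the left of $\Gamma_n$, plus $|U_n(t,\Gamma_n-)-\bar U|\,dt$. Up to the error of the scheme, $\mu_n$ controls all entropy productions of $\tilde U_n$. By the energy balance, $\mu_n\to0$ locally.

\step{2) Improvement of the strengths.} Fix a small $\delta<\delta_0$. Suppose that, after a rescaling, $\tilde U_n$ tends to a constant $U_*$ in the triangle $\{-1<t<0,\ |x|<\Lambda|t|\}$. Suppose also that $\mu_n\to0$ there, and that the fronts on the left of $\Gamma_n$ have strength at most $\delta$. We claim that on the left of $\Gamma_n$
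\begin{equation}\label{E:impr}
|U_n-U_*|\lesssim\delta^2+o(1)\qquad\text{for }t>-1/4,\ |x|\le2\Lambda|t|/3 .
\end{equation}
By Lemmas~\ref{L:weak} and~\ref{L:bal}, the mass is bounded away from the base. The waves born on the left of $\Gamma_n$ have total strength $O(\delta^2)$, and the losses~\eqref{E:loss} there are $O(\delta^2)$.

Choose a time near $-3/4$ at which both $\tilde U_n$ and the left trace converge. By Lemma~\ref{L:spread}, at that time
\[
r_n(x')-r_n(x)\lesssim x'-x+\delta^2+o(1),\qquad x<x'<\Gamma_n .
\]
This turns the $L^1$ convergence into the bound $|r_n-r_*|\lesssim\delta^2+o(1)$ up to $\Gamma_n$, away from the sides of the triangle. The $2$-characteristics carry the bound to later times.

The shock relation now gives the same bound for $s_n$ on the left side of $\Gamma_n$. At a time near $-1/2$ the bound for $s_n$ also holds at a fixed distance from $\Gamma_n$, by the mirror image of the previous argument. Following $1$-characteristics backward we obtain~\eqref{E:impr}.

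\step{3) Conclusion.} Fix a small trapezoid in $O$. By the maximal inequality, we can choose times $t_n$ near its base at which the maximal function of the time marginal of $\mu_n$ tends to zero. At $t_n$ all strengths on the left of $\Gamma_n$ are $o(1)$.

Suppose that a front stronger than $\delta$ first appears there, in the trapezoid, at time $t_n+\rho_n$. Center the coordinates at that interaction and rescale by $\rho_n$. The rescaled measures $\mu_n$ tend to zero on bounded sets. So the rescaled $\tilde U_n$ tend to a constant, by Theorem~\ref{T:quoted}(2) if $\rho_n\to0$ and by hypothesis otherwise. By~\eqref{E:impr} the new front has strength $O(\delta^2)+o(1)<\delta$, a contradiction.

Hence no such front appears, and~\eqref{E:impr} applies at a fixed scale. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

By a diagonal argument, (1) has the following consequence.
\begin{equation}\label{E:reg}
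\parbox{.85\textwidth}{If some blow-up of $V$ at $P$ is a constant $\bar U$, then for each $\delta>0$ there is a neighborhood of $P$ on which $|U_n-\bar U|\le\delta$ for large $n$.}
\end{equation}

Given a number $R$, we call $R-r$ the \emph{deficit}. The sequence is \emph{flat} on a set if $r_n\to R$ locally uniformly there. In the interior of such a set all strengths tend to zero, and so does the dissipation, by Lemma~\ref{L:weak}.

\begin{lemma}\label{L:simple}
Suppose that on an open set $V$ has $r=R$ and the dissipation of $U_n$ tends to zero. Then $V$ is locally Lipschitz there, and it is constant along segments of speed $-c(V)$, which we call \emph{$1$-lines}.
\end{lemma}

\begin{proof}
We have $v_t+h(v)_x=0$, with $h''>0$. By solving a Goursat problem, every smooth function of $v$ is the restriction to $\{r=R\}$ of an entropy of the system. So $v$ conserves all entropies of the scalar equation, and Oleinik's inequality holds in both directions of time.
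\end{proof}

\subsection{Characteristics with constant state}

For a constant state $\bar U$ define Lipschitz potentials by
\[
dX=(v-\bar v)dx+(u-\bar u)dt,\qquad dY=(u-\bar u)dx-(p-\bar p)dt .
\]
Write $f(v|\bar v)=f(v)-f(\bar v)-f'(\bar v)(v-\bar v)$. Then $A=Y-\bar cX$ satisfies
\begin{equation}\label{E:A}
A_t+\bar cA_x=-p(v|\bar v),\qquad A_x=r-\bar r-h(v|\bar v),
\end{equation}
and $p(v|\bar v)\simeq h(v|\bar v)\simeq|v-\bar v|^2$. We say that a ray of speed $\bar c$ \emph{carries} $\bar U$ if $X$ and $Y$ are constant on it, and we normalize them to vanish there. This happens if $V=\bar U$ on one side of the ray. It also happens if the ray is a limit of characteristics along which $U_n\to\bar U$.

\begin{lemma}\label{L:line}
If the ray $\{x=\bar ct,\ t<0\}$ carries $\bar U$, then $A\le0$ for $t<0$. If the ray $\{x=\bar ct,\ t>0\}$ carries $\bar U$, then $A\ge0$ for $t>0$. If both do, then $V\equiv\bar U$.
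\end{lemma}

\begin{proof}
In a strip around the ray, $A$ is bounded. So $v-\bar v$ is square integrable there by~\eqref{E:A}. Any limit of translates of $(X,Y)$ to infinity along the ray therefore has $X_x=0$. Hence it has $X=0$, then $Y_x=X_t=0$, and $Y=0$. Thus $A$ tends to zero along every parallel ray, and it is nonincreasing on it. If both rays carry $\bar U$ we get $A\equiv0$, and~\eqref{E:A} gives $V\equiv\bar U$.
\end{proof}

\begin{corollary}\label{C:line}
For each $\delta>0$ there is $\theta>0$ with the following property. Let the error of $U$ be at most $\theta$, and let $U$ oscillate by at most $\theta$ along a characteristic $\xi$ on $[-1,1]$. Then $U$ oscillates by at most $\delta$ in the ball of radius $\theta$ around $(0,\xi(0))$.
\end{corollary}

\begin{proof}
Otherwise take $\theta_n\to0$, rescale by $\theta_n$, and use Lemmas~\ref{L:line} and~\ref{L:unif}(1).
\end{proof}

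\subsection{Entropies adapted to a level of $r$}

Fix a level $k$. By solving Goursat problems we find entropy pairs such that on the line $r=k$
\[
\eta_0=c^{-1/2},\quad q_0=c^{1/2},\qquad\eta_1=q_1=0,\quad\partial_r\eta_1=-c^{-1/2},
\]
and $\partial_r^2\eta_1$ is as negative as we like. The Hessian of an entropy, as a function of $(v,u)$, is diagonal in the basis of eigenvectors. On the line, the entry of $D^2\eta_1$ for the first family is a positive multiple of $-c^{-1/2}h''$. So $\eta_1$ is strictly concave near the line, and its production at a weak shock is comparable to $|\sigma|^3$. From $\partial_r(q-c\eta)=-c_r\eta$ we obtain, for $|r-k|\le\delta_*$ with $\delta_*$ small,
\begin{equation}\label{E:etas}
|q_0-c\eta_0|\lesssim|r-k|,\qquad|q_1-c\eta_1|\lesssim|r-k|^2,\qquad\eta_1q_0-\eta_0q_1\gtrsim|r-k|^2 .
\end{equation}
We also take $\delta_*$ so small that a front across which $r$ changes by at most $2\delta_*$ is not strong.

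\begin{lemma}\label{L:level}
\begin{enumerate}
\item Let $z_1<z_2$ be $2$-characteristics or $2$-rarefaction fronts. Suppose that $|r-k|\le\delta$ along them, and $|r-k|\le\delta_*$ between them. Then for any two times the width $w=z_2-z_1$ satisfies
\[
w(t)\lesssim w(t')+(\delta+o(1))|t-t'| .
\]
\item Let $\xi$ be a $2$-characteristic on $[-\tau,\tau]$ along which $|r-k|\le\delta$, and put $\Phi=\int_{\xi(t)}^x\eta_0$. Suppose that $|r-k|\le\delta_*$ in the layer $\{0<\Phi<w\}$. Then
\[
m(t)=\frac1{w^2}\int_{\{0<\Phi<w\}}(w-\Phi)\eta_1\,dx\qquad\text{satisfies}\qquad|m(0)|\lesssim\frac w\tau+\delta+o(1).
\]
If the $2$-rarefactions in the layer have total strength $V^+$ at time $0$, then at that time $|r-k|\lesssim w/\tau+\delta+V^++o(1)$ on $\{0<\Phi<w/2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a large constant $\lambda$ and small $\delta_*$, the entropies $\eta_0\pm\lambda\eta_1$ are comparable to $1$, and one is concave and the other convex. Integrate them between the curves and use~\eqref{E:etas}.

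(2) Let $\pi_i$ be the production of $\eta_i$ at time $t$, and let $f_i=q_i-\dot\xi\eta_i$ on $\xi$. Then $\Phi_t=-q_0+f_0+\pi_0((\xi,x))$, and
\[
w^2\dot m=wf_1+\int\Big(\eta_1q_0-\eta_0q_1-\eta_1f_0-\eta_1\pi_0((\xi,x))\Big)dx+\int(w-\Phi)\,d\pi_1 .
\]
Since $|\eta_1|\lesssim\delta_*\eta_0$, the term with $\pi_0$ is at most $C\delta_*\int(w-\Phi)d|\pi_0|$ in absolute value. It is absorbed by half of the last term. By~\eqref{E:etas} and the Cauchy--Schwarz inequality,
\begin{equation}\label{E:ric}
w\dot m\ge\frac{m^2}C+\frac1{2w}\int(w-\Phi)\,d\pi_1-C\delta^2-o(1).
\end{equation}
A solution of this Riccati inequality which stays bounded on $[-\tau,\tau]$ satisfies the stated bound.

For the last claim, note that $r$ increases from left to right by at most $V^+$. This gives the upper bound. If $r=k-a$ at a point where $\Phi<w/2$, it also gives $m\ge a/C-C(\delta+V^+)$.
\end{proof}

\subsection{Characteristics carrying the maximal value}

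Nothing is assumed in the next statement about the behavior of $s$ along $\xi$.

\begin{proposition}\label{P:key}
For each $\delta>0$ there is $\theta>0$ with the following property. Let the error of $U$ be at most $\theta$, and let $\xi$ be a $2$-characteristic on $[-1,1]$. Assume that $r\ge R-\theta$ along $\xi$, and $r\le R+\theta$ within distance $1$ on its right. Then $r(0,x)\ge R-\delta$ for $\xi(0)<x<\xi(0)+\theta$.
\end{proposition}

\begin{proof}
Let $\delta\le\delta_*$, and suppose that the statement fails for $\theta_n\to0$. We may assume that $R$ does not depend on $n$.

\step{1) Choice of the scale.} Let $d(t)$ be the value of $\Phi$, with $k=R$, at the first point on the right of $\xi(t)$ where $r<R-\delta$. For each large $n$ this function has a positive lower bound, and $d(0)\to0$.

Take $L_n\to\infty$ with $L_n^2d(0)\to0$. Starting from $t=0$, move as long as possible to a time $t'$ with $|t'-t|\le L_nd(t)$ and $d(t')<(1-1/L_n)d(t)$. This stops after a total displacement $o(1)$. Center the coordinates at the final time and rescale so that $d(0)=1$. Then $d\ge1-1/L_n$ for $|t|\le L_n$.

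Lemma~\ref{L:level}(2) gives $m\to0$ at all times, for every $w<1$. As $r_n\le R+o(1)$, the limit has $r=R$ in the strip $\{0<\Phi<1\}$. By~\eqref{E:ric} the dissipation vanishes there. So Lemma~\ref{L:simple} applies, and $d\Phi=c^{-1/2}(dx-c\,dt)$ in the strip.

Points where $r_n<R-\delta$ converge to the point $P$ at time $0$ on the right edge of the strip. The $1$-lines cross the strip from the right edge to the left one, and do not meet inside it. Those which leave the edge at times $t\downarrow0$ therefore converge, and their states tend to a state $\bar U$ with $\bar r=R$. Let $V$ be a blow-up of the limit at $P$. It is defined on $\R^2$, it satisfies $r\le R$, and
\[
V=\bar U\qquad\text{for }|x|<\bar ct .
\]
By~\eqref{E:reg}, we reach a contradiction if we prove that $V\equiv\bar U$.

\step{2) The set where $V=\bar U$.} Lemma~\ref{L:line} gives $A\ge0$ for $t>0$, hence everywhere by~\eqref{E:A}. Since $r\le R$, we have $A_x\le-h(v|\bar v)\le0$. In particular $A=0$ for $t\ge0$, $x\ge-\bar ct$. Moreover
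\begin{equation}\label{E:cone}
\lambda A_x\le A_t+\bar cA_x\le0\qquad\text{wherever }p(v|\bar v)\le\lambda h(v|\bar v),
\end{equation}
and the last condition holds everywhere if $\lambda$ is large. So either $A\equiv0$, and we are done, or $\{A=0\}=\{x\ge g(t)\}$ for a Lipschitz function $g$ with $g(0)\le0$. On this set $V=\bar U$.

\step{3) The speed of $g$.} We claim that $\dot g\ge-\bar c$ almost everywhere. Otherwise take a point of differentiability with $\dot g<-\bar c$ at which $V$ has a left trace $U^-$, by Theorem~\ref{T:quoted}(3).

If $U^-\ne\bar U$, the Rankine--Hugoniot condition gives $-[p]/[v]>\bar c^2$, hence $v^-<\bar v$. This is an expansive $1$-discontinuity, which violates the energy inequality. If $U^-=\bar U$, then $V$ is uniformly close to $\bar U$ near the point, by~\eqref{E:reg}. As $p''=2ch''$, \eqref{E:cone} holds near the point for every $\lambda>2\bar c$. This gives $\dot g\ge\bar c-\lambda$ for all such $\lambda$, a contradiction again.

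Thus $V=\bar U$ on the half-plane $x>-\bar ct$. The mirror image of Lemma~\ref{L:line} gives $V\equiv\bar U$.
\end{proof}

\section{Main estimate}\label{S:main}

\subsection{Cancellation of weak shocks}\label{Ss:canc}

We first estimate a weak shock by the waves which are born near it. A shock which is cancelled has strength $O(\nu)$ just before, so the next lemma applies to it with $\sigma'=o(1)$. We decrease $\delta_*$ if necessary.

\begin{lemma}\label{L:pers}
Fix $\varrho\in(0,1]$ and $\delta\le\delta_*$. Consider in a domain a $1$-shock with strength $\sigma$ at time $\varrho$, whose continuation has strength $\sigma'$ at a time $\tau\in[\varrho,1]$. Let $\D$ be the set of points of the domain within distance $2\Lambda\varrho$ of this shock curve. If $r$ oscillates by at most $\delta$ on $\D$ and $M(\D)\le1/\delta$, then
\[
\sigma\lesssim\varrho^{-11/10}\big(\sigma'+B_1(\D)\big)+o(1).
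\]
\end{lemma}

\begin{proof}
Put $e=\sigma'+B_1(\D)+o(1)$. We may assume that $e\varrho^{-11/10}$ is small. Draw the two backward $1$-characteristics from the sides of the shock at time $\tau$. They enclose the shock. Let $w(t)$ be their distance. Let $T(t)$ be the total strength of the $1$-fronts between them, and $T_0(t)$ the sum of their signed sizes. We go backward in time as long as $w\le\varrho$ and $T\lesssim\delta_*$.

The $1$-mass between the curves after time $t$ is $O(T(t)+e)$. By Lemma~\ref{L:int}, the crossings change $T_0$ by at most $Ca_2^2M_2(T(t)+e)$ in total. Interactions of $1$-fronts change it by $O(\delta_*(T(t)+e))$. Therefore
\[
|T_0(t)|\lesssim e+\delta_*T(t).
\]
By Lemma~\ref{L:spread} with age $t$, the $1$-rarefactions between the curves have strength $O(w/t+e)$. Hence $T\lesssim w/t+e$.

At each time the states between the curves differ by $O(\delta_*)$. So the mirror images of~\eqref{E:W} and~\eqref{E:pi} give
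\[
w(t)\lesssim\int_t^\tau\big(|T_0|+\delta_*T\big)dt'+o(1)\lesssim e+\delta_*\int_t^\tau\frac{w(t')}{t'}\,dt' .
\]
By Gronwall's lemma $w\lesssim et^{-1/10}$, and $T\lesssim et^{-11/10}$. Backward in time, an interaction increases $T$ at most by a bounded factor and by $O(\nu)$. So the two conditions persist down to $t=\varrho$, where $\sigma\le T$.
\end{proof}

In the rest of this subsection $r\le R+o(1)$ everywhere under consideration. We let $\xi'$ be a $2$-characteristic which ends at the origin. We let $\Delta$ be the region between $\xi'$ and another characteristic, of either family, which lies above $\xi'$ (at later times) for all the abscissae $x\le0$ considered. We assume that
\begin{equation}\label{E:H}
R-r\le\delta_1\qquad\text{on $\Delta$ and along $\xi'$},
\end{equation}
where $\delta_1$ is a small constant depending only on $p$ and $K$. Thus $1$-fronts enter $\Delta$ through $\xi'$ and move to the left, while $2$-fronts enter only at the left end of $\Delta$. Finally, $L$ is a large constant depending only on $p$ and $K$.

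A shock entering $\Delta$ could be weakened at once by a rarefaction born just outside $\Delta$. The next lemma controls this effect, using the fact that $\xi'$ is not absorbed by a shock.

\begin{lemma}\label{L:one}
Assume~\eqref{E:H} for $x\ge-L^3$. Let $x_0\in[-2,-1]$ and $\varrho\in(0,1]$. Consider a $1$-shock of strength $\sigma$ at a point $P\in\Delta$ with abscissa in $[-4,x_0-\varrho]$. Let $\sigma'$ be the strength of its continuation in $\Delta$ after a time at most $L$. Put $\Delta'=\Delta\cap\{x\le x_0\}\cap B(P,L^2)$. Then
\[
\sigma\lesssim\varrho^{-2}e^{3/5}+\sigma_+^4+o(1),\qquad e=\sigma'+B_1(\Delta'),\quad\sigma_+=a_1(\Delta').
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{P:key} and Lemma~\ref{L:weak}, the mass is $O(1)$ in $\Delta'$ and in a fixed layer on the right of $\xi'$. Fix $\delta'$ small compared with the inverse of this mass. If $\delta_1$ is small, Proposition~\ref{P:key} gives a thinner layer, of width $\theta'$, where the deficit is at most $\delta'$. Lemma~\ref{L:pers} applies in the union of $\Delta'$ and this layer.

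Let $d\le\varrho/C$. If $P$ is at distance at least $d$ from $\xi'$, Lemma~\ref{L:pers} gives
\begin{equation}\label{E:far}
\sigma\lesssim d^{-11/10}e+o(1).
\end{equation}
Suppose that $P$ is closer to $\xi'$. Let $t_P$ be its time, and let $k$ be the value of $r$ on $\xi'$ at that time. For a large constant $\lambda$, put $d_i=\theta'\lambda^{-i}$ and
\[
\mathcal L_i=\Big\{0<x-\xi'(t)<d_i,\ |t-t_P|<(1+2^{-i})\frac\varrho{4\Lambda}\Big\},\qquad A_i=\sup_{\mathcal L_i}|r-k|\lesssim\delta'.
\]
By~\eqref{E:loss}, $|r-k|\lesssim\sigma_+^2$ along $\xi'$ during these times. We claim that
\begin{equation}\label{E:rec}
A_{i+1}\lesssim\frac{A_i}\lambda+A_i^4+\sigma_+^2+\frac{2^id_i}\varrho+o(1),
\end{equation}
with a constant independent of $\lambda$. We may assume that $2^id_i/\varrho$ is small.

Let $\mathcal L'$ be the layer of width $d_i/C_1$, with $C_1$ large, whose time range is halfway between those of $\mathcal L_i$ and $\mathcal L_{i+1}$. A $1$-shock in $\mathcal L'$ reaches $\xi'$, or is cancelled, within a time $O(d_i/C_1)$. Apply Lemma~\ref{L:pers} at this scale, and use $B_1(\mathcal L_i)\lesssim A_i^2$. We get $a_1(\mathcal L')\lesssim\sigma_++A_i^2+o(1)$, hence
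\[
B_2(\mathcal L')\lesssim\sigma_+^2+A_i^4+o(1).
\]
Let $\tau=\min\{2^{-i}\varrho,\ d_i/A_i\}/C_2$ with $C_2$ large. By Lemma~\ref{L:level}(1), a $2$-rarefaction front at distance $O(d_{i+1})$ from $\xi'$ stays in $\mathcal L'$ when followed backward for a time $\tau$. By Lemma~\ref{L:spread} these fronts have total strength $\lesssim d_{i+1}/\tau+B_2(\mathcal L')+o(1)$. Now Lemma~\ref{L:level}(2) gives~\eqref{E:rec}.

Choose $\lambda$ large, and then $\delta'$ small. Iterating~\eqref{E:rec} yields $A_i\lesssim d_i^{9/10}/\varrho+\sigma_+^2+o(1)$. Follow the shock from $P$ until it is at distance $d$ from $\xi'$, where~\eqref{E:far} holds, or until the time which defines $\sigma'$, if that comes first. Lemma~\ref{L:pers} at scale $d$ gives
\[
\sigma\lesssim d^{-11/10}e+\big(d^{9/10}/\varrho+\sigma_+^2\big)^2+o(1).
\]
It remains to take $d=\varrho(e+\epsilon)^{1/3}/C$ and let $\epsilon\to0$.
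\end{proof}

\begin{corollary}[Unique continuation]\label{C:uc}
Assume~\eqref{E:H} for $x\ge-L^3$. If the sequence is flat on $\Delta\cap\{x<-3\}$, then it is flat on $\Delta\cap\{x<-2\}$.
\end{corollary}

\begin{proof}
Let $\sigma_j$ be the upper limit of the largest strength of a $1$-front in $\Delta\cap\{x\le-2+2^{-j}\}$. By~\eqref{E:loss} the deficit in this set is $O(\sigma_j^2)$. So the $1$-waves born in any ball of radius $L^2$ have strength $O(\sigma_j^4)$. Every $1$-shock is cancelled or reaches the flat part within a bounded time. Lemma~\ref{L:one} gives $\sigma_{j+1}\lesssim4^j\sigma_j^{12/5}$. Since $\sigma_0\lesssim\delta_1^{1/3}$, we get $\sigma_j\to0$.
\end{proof}

The same argument works over an unbounded number of scales, because the $2$-waves can be spent only once in cancelling $1$-shocks. Consider the slabs $\{-4\le x\le-1\}$ and $\{-2^{k+2}\le x\le-2^{k+1}\}$, $k\ge1$. Let $\sigma_k$ be the largest strength of a $1$-front of $\Delta$ in the $k$-th slab.

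\begin{proposition}\label{P:budget}
Let $X_n\le-4$, and assume~\eqref{E:H} for $x\ge L^3X_n$. Suppose that
\begin{enumerate}
\item the upper boundary of $\Delta$ is a $2$-characteristic along which $r\to R$ uniformly, and at abscissa $x\le-1$ it lies at most $L|x|/8$ above $\xi'$;
\item the deficit is at most $\delta\le\delta_1$ on $\Delta\cap\{x\le X_n\}$;
\item $\sum_k\sigma_k$ is bounded independently of $n$.
\end{enumerate}
Then the deficit on $\Delta\cap\{x\le-2\}$ is at most $\psi(\delta)+o(1)$. Here $\psi(\delta)\to0$ as $\delta\to0$, and $\psi$ does not depend on the bound in (3).
\end{proposition}

\begin{proof}
For $x_0\in[-2,-1]$ let $\sigma_k(x_0)$ be defined as $\sigma_k$, using only $\Delta\cap\{x\le x_0\}$. Put $Z(x_0)=\limsup_n\sum_k\sigma_k(x_0)^2$, which is finite by (3). Each slab has mass $O(1)$. By Lemma~\ref{L:bal} and~\eqref{E:loss}, in $\Delta\cap\{L^2X_n\le x\le x_0\}$ we have, up to $o(1)$,
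\[
M_2\lesssim1+Z(x_0),\qquad R-r\lesssim a:=\min\{\delta_1,\ \delta+Z(x_0)\},\qquad B_1\lesssim a^2(1+Z(x_0)).
\]
By (1) and~\eqref{E:loss}, the shocks which leave through the upper boundary have strength $o(1)$. Apply Lemma~\ref{L:one}, after rescaling, to each slab which meets $\{x>X_n\}$. For every $\epsilon>0$ and large $n$ we obtain, uniformly in $k$,
\[
\sigma_k(x_0-\varrho)^2\lesssim\varrho^{-4}e_k+\sigma_{k,+}^8+\epsilon\sigma_k .
\]
Here $e_k$ is the strength of the $1$-waves born in the boundedly many neighboring slabs, and $\sigma_{k,+}$ is the largest $\sigma_{k'}(x_0)$ among these slabs. The remaining slabs contribute $O(\delta^{2/3})$ to $Z$. Sum over $k$, use (3), and let $\epsilon\to0$:
\[
Z(x_0-\varrho)\lesssim\delta^{2/3}+\varrho^{-4}a^2(1+Z(x_0))+\min\{\delta_1^2,Z(x_0)^3\}\,Z(x_0).
\]
Since $Z(-1)\le Z(-2)+C\delta_1^{2/3}$, the choice $x_0=-1$, $\varrho=1$ gives $Z(-1)\lesssim\delta_1^{2/3}$. Then $Z_j=Z(-2+2^{-j})$ satisfies $Z_{j+1}\lesssim16^j(\delta^{2/3}+Z_j^2)$. For $\delta=0$ and small $\delta_1$ this recursion tends to zero. Hence $Z(-2)\le\inf_jZ_j$ tends to zero with $\delta$.
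\end{proof}

\subsection{A minimal counterexample}\label{Ss:min}

A \emph{counterexample} consists of an admissible sequence $U_n$, domains $\Omega_n$ extending up to $t=0$, and finite intervals of scales $J_n$, called \emph{windows}. We require that $\Omega_n$ contains the points $(t,0)$ whose scale is in $J_n$, and that the number of scales of $J_n$ which are active in $\Omega_n$ tends to infinity. Its \emph{levels} $R,S$ are the limits of the suprema of $r_n,s_n$ on $\Omega_n\cap Q_{\min J_n}$.

Suppose that Theorem~\ref{T:active} fails. Then counterexamples exist. By a diagonal argument there is one for which $R+S$ is minimal, and we fix it. Minimality is used in the following form.
\begin{equation}\label{E:min}
\parbox{.85\textwidth}{At any sequence of vertices, domains and windows as above in which $r\le R-\delta$ and $s\le S+o(1)$, for some $\delta>0$, have a bounded number of active scales.}
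\end{equation}

A \emph{refinement} is obtained by passing to a subsequence and to subwindows in which the number of active scales still tends to infinity. By minimality it has the same levels. Any quantity which is additive over scales and bounded becomes $o(1)$ on a suitable refinement.

A sequence of times is \emph{deep} if the numbers of active scales of the window before and after it both tend to infinity. A property which holds along all deep sequences holds at all times of a refinement. From now on we consider only deep times, and limits $V$ are taken after rescaling such a time to $-1$. In the limit $\Omega_n$ contains $\{|x|<c_*|t|\}$.

A \emph{top characteristic} is a sequence of $2$-characteristics which stay in $\Omega_n\cap\{x<0\}$ throughout the window, and along which $r\to R$ uniformly. One exists on a refinement. Indeed, split the active scales into two halves. The later half has level $R$, so it contains points where $r\to R$. The backward characteristics from these points are top characteristics in the earlier half, once its last few scales are removed.

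Among all refinements and all top characteristics, choose $\xi$ so that
\[
\liminf_n\ \inf\{\xi_n(t)/|t|:\ t\text{ in the window}\}
\]
is maximal. This is again possible by a diagonal argument. Put
\[
\mathcal S_\theta=\{0\le x-\xi(t)\le\theta|t|\}.
\]
By maximality, for no $\theta>0$ is there a top characteristic which stays on the right of $\mathcal S_\theta$ throughout a refinement.

By Proposition~\ref{P:key} the deficit on $\mathcal S_\theta$ is small when $\theta$ is small. Fix $\theta_1<c_0$ such that it is at most $\delta_1$ on $\mathcal S_{\theta_1}$. Lemma~\ref{L:level}(1) and a continuity argument give a constant $C_*$ with the following property.
\begin{equation}\label{E:back}
\parbox{.85\textwidth}{Let $C_*(\theta+\delta)\le\theta_1$. A $2$-characteristic which at some time is in $\mathcal S_\theta$ with deficit at most $\delta$ is in $\mathcal S_{C_*(\theta+\delta)}$ at all earlier times.}
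\end{equation}

Call a $2$-characteristic \emph{high} if it runs between $\xi$ and the line $x=2c_0|t|$ and its deficit is at most $\delta_2$. We take $\delta_2\le\min\{\delta_1,\theta_1/(2C_*)\}$, as small as required in the proof of Lemma~\ref{L:flat}. We also require that, for some $N_1$ and large $n$, every high characteristic meets $\mathcal S_{\theta_1/(2C_*)}$ in each period containing $N_1$ active scales. Such $\delta_2$ and $N_1$ exist, since otherwise a diagonal sequence would contradict the maximality of $\xi$.

Our goal is the following statement.

\begin{proposition}\label{P:inner}
On a refinement, there is no strong $1$-front in $\{\xi(t)\le x\le c_0|t|\}$.
\end{proposition}

There are two cases.
\begin{enumerate}
\item[(A)] For some $\theta>0$, a high characteristic $\xi'$ stays outside $\mathcal S_\theta$ throughout a refinement.
\item[(B)] For each $\theta>0$ there is $N(\theta)$ such that, for large $n$, every high characteristic meets $\mathcal S_\theta$ in each period containing $N(\theta)$ active scales.
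\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{P:inner} in case (A)]
By the choice of $\delta_2$ and~\eqref{E:back}, $\xi'$ lies in $\mathcal S_{\theta_1}$ on a refinement. So there is no strong front between $\xi$ and $\xi'$. Prolong $\xi'$ by a forward path, and let $\Omega'_n$ be the part of $\Omega_n$ on its right. On the later half of the window, the level of $r$ in $\Omega_n'$ is smaller than $R$. Otherwise we would find a top characteristic on the right of $\mathcal S_\theta$ in the earlier half. By~\eqref{E:min}, $\Omega_n'$ has no active scale on a further refinement.
\end{proof}

\subsection{The flat region}

In this subsection and the next one we are in case (B).

\begin{lemma}\label{L:sector}
There is $\theta_3>0$ such that the deficit on $\mathcal S_{\theta_3}$ tends to zero along all deep times.
\end{lemma}

\begin{proof}
Choose $\theta_2\le\theta_1/(2C_*)$ such that the deficit on $\mathcal S_{\theta_2}$ is at most $\delta_2$. Given a deep time $t'$, put $w=\theta_2|t'|$ and let $\xi'$ be the backward characteristic from $(t',\xi(t')+w)$. It is high, and it stays in $\mathcal S_{\theta_1}$. Let $\Delta$ be the region between $\xi$ and $\xi'$. We apply Proposition~\ref{P:budget}, with the origin at the endpoint of $\xi'$ and with $w$ as the unit of length.

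Hypothesis (1) follows from Lemma~\ref{L:level}(1). For small $\theta$, the curve $\xi'$ meets $\mathcal S_\theta$ at a time $t_0$ which precedes $t'$ by at most $N(\theta)$ active scales. By~\eqref{E:back} and Proposition~\ref{P:key}, hypothesis (2) holds up to that point, with $\delta\to0$ as $\theta\to0$. Hypothesis (3) follows from Lemma~\ref{L:tame}(2).

Since $\theta$ is arbitrary, the deficit on the section of $\Delta$ at time $t'-Cw$ tends to zero. By Lemma~\ref{L:level}(1), this section has width $\gtrsim w$ if $\delta_2$ is small. As $t'$ is arbitrary, the lemma follows.
\end{proof}

In a limit $V$, call a point $P$ on the right of $\xi$ \emph{accessible} if there is a state $U^-$, with $r^-=R$, such that the following holds. Consider the segment of speed $-c(U^-)$ going forward from $P$ to $\xi$. In the open triangle bounded by this segment, by $\xi$ and by the horizontal line through $P$, the function $V$ is locally Lipschitz with $r=R$. Moreover $V$ tends to $U^-$ at $P$ and at the interior points of the segment.

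By~\eqref{E:reg}, the sequence is flat on this triangle. If the points of a curve of positive speed are accessible before some time, then the point at that time is accessible too. Indeed the corresponding segments do not cross, so they converge together with their speeds.

\begin{lemma}\label{L:flat}
The limit of the endpoints of a sequence of high characteristics is accessible, unless it lies on $\xi$.
\end{lemma}

\begin{proof}
Let $\xi'$ be high and end at the deep time $t'$. If its endpoint is in $\mathcal S_{\theta_3/2}$, use Lemmas~\ref{L:sector} and~\ref{L:simple}. Otherwise let $t_0$ be the last time at which it lies in $\mathcal S_{\theta_3/2}$. This time is deep, by (B). Rescale so that $t_0=-1$.

For $\tau>-1$ consider the point at time $\tau$ on the right boundary of $\mathcal S_{\theta_3/2}$. Let $\zeta_\tau$ be the backward $1$-characteristic of $U_n$ from this point. Let $\ell_\tau$ be the straight line which prolongs the $1$-line of $V$ through it. It depends continuously on $\tau$. Let $P_\tau$ be the point where $\ell_\tau$ meets $\xi'$. Let $\tau'$ be the first value for which $P_\tau$ is the endpoint of $\xi'$, with $\tau'=0$ if $t'\to0$.

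Call $\tau<\tau'$ \emph{good} if the sequence is flat on the region between $\xi$, $\xi'$, $\{t=-1\}$ and $\zeta_\tau$, except possibly at $P_\tau$. Where the sequence is flat, the loss of $s$ along $\zeta_\tau$ tends to zero by~\eqref{E:loss}, so that $\zeta_\tau\to\ell_\tau$. Values near $-1$ are good. Suppose that all values below $\tau^*<\tau'$ are good. We show that $\tau^*$ and all slightly larger values are good.

\step{1) The deficit is at most $\delta_1$ near $\ell_{\tau^*}$, up to and including $P_{\tau^*}$.} At interior points this follows from Corollary~\ref{C:line}, applied to $\zeta_\tau$ with $\tau\uparrow\tau^*$. For the endpoint, take good values $\tau$ such that $P_\tau$ precedes $P_{\tau^*}$ strictly and is close to it. The state along $\zeta_\tau$ converges to a constant up to $\xi'$.

Beyond $\xi'$, the curve $\zeta_\tau$ enters a layer where the deficit is at most $\delta'$, by Proposition~\ref{P:key} applied to $\xi'$. Here $\delta'\to0$ as $\delta_2\to0$, and only the width of the layer depends on $\tau^*$. On a fixed fraction of this layer, $s$ loses $O(\delta'^2)$ along $\zeta_\tau$, by Lemma~\ref{L:weak} and~\eqref{E:loss}. So Corollary~\ref{C:line} applies at $P_\tau$, at a scale independent of $\tau$, provided that $\delta_2$ is small in terms of $\delta_1$ only.

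\step{2) Continuation.} Let $\tau\ge\tau^*$ be close to $\tau^*$. Let $x_1$ be the supremum of the abscissae up to which the region between $\xi'$ and $\zeta_\tau$ is flat. By Lemma~\ref{L:sector}, it exceeds the abscissa of the starting point of $\zeta_\tau$. Up to $x_1$ we have $\zeta_\tau\to\ell_\tau$. So by Step 1 the deficit in this region is at most $\delta_1$ near $x=x_1$.

If $x_1$ is smaller than the abscissa of $P_\tau$, then Corollary~\ref{C:uc}, used at a small scale, extends the flat part beyond $x_1$. This is impossible, so $\tau$ is good.

Thus all $\tau<\tau'$ are good. By Lemma~\ref{L:level}(1), the distance between $\xi$ and $\xi'$ stays bounded below. Both curves lie in $\{|x|\le\Lambda|t|\}$, so $t'$ does not tend to $0$. The line $\ell_{\tau'}$ shows that the endpoint is accessible.
\end{proof}

\subsection{The boundary of the flat region}

Put
\[
y_n(t)=\sup\{x\le2c_0|t|:\ r_n(t,x)\ge R-\delta_2\}.
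\]
By Lemma~\ref{L:flat}, the limits of the points $(t,y_n(t))$ are accessible. We show that they move along a $2$-shock.

\begin{lemma}\label{L:front}
Let $\Gamma_n\to\Gamma$ be the forward $2$-paths from $(-1,y_n(-1))$. As long as $\Gamma(t)<2c_0|t|$, the point $(t,\Gamma(t))$ is accessible. Moreover, along a subsequence, $y_n=\Gamma_n$ at each slightly later time, for large $n$.
\end{lemma}

\begin{proof}
Following characteristics backward, we see that $r<R-\delta_2$ between $\Gamma_n$ and the line $x=2c_0|t|$. Suppose that $P=(\bar t,\Gamma(\bar t))$ is accessible, with state $U^-$. We show that $y_n=\Gamma_n$ at slightly later times. These points of $\Gamma$ are then accessible by Lemma~\ref{L:flat}, and the statement follows by continuity in time.

\step{1) The state on the right.} Apply~\eqref{E:min} at the vertices $(\bar t,\Gamma_n(\bar t))$, to the domain on the right of $\Gamma_n$. Along a subsequence, each of its active scales stays bounded or tends to infinity. By Lemma~\ref{L:tame} there are $\rho_0>0$ and $\rho_n\to0$ such that $U_n(\bar t)$ has bounded variation on $(\Gamma_n+\rho_n,\Gamma_n+\rho_0)$.

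If $\rho_n\to0$ slowly enough, the upper limit of the variation on $(\Gamma_n+\rho_n,\Gamma_n+\rho)$ tends to zero with $\rho$. Let $U^+$ be the resulting limit state, so that $r^+\le R-\delta_2$. Let $\Gamma_n^+$ be the forward $2$-path from $(\bar t,\Gamma_n(\bar t)+\rho_n)$.

Now blow up at $P$ along a diagonal sequence, and call the limit again $V$. By Lemma~\ref{L:stab}, $U_n\to U^+$ locally uniformly on the right of $\Gamma_n^+$, up to that curve. Since $P$ is accessible, $V=U^-$ for $t>0$, $x<-c(U^-)t$.

\step{2) $V$ solves the Riemann problem.} Let $U^m$ be the middle state of the Riemann problem $(U^-,U^+)$. Let $\tilde U$ be its solution, modified by extending $U^m$ across the shocks. Denote by $E(U|\tilde U)$ the relative energy, and put $q(U|\tilde U)=(p-\tilde p)(u-\tilde u)$. For $t>0$ the function $\tilde U$ is a locally Lipschitz solution with $\tilde u_x\ge0$. Hence
\begin{equation}\label{E:rel}
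E(V|\tilde U)_t+q(V|\tilde U)_x\le-\tilde u_x\,p(v|\tilde v)\le0,
\end{equation}
and the same holds for $U_n$ up to $o(1)$.

Suppose that the $2$-wave is a shock. Let $U(a)$, $a\ge0$, be the left states of the $2$-shocks with right state $U^+=U(0)$, and let $\lambda(a)$ be their speeds. The Rankine--Hugoniot condition gives
\[
\frac d{da}\Big(q(U(a)|U^m)-\lambda(a)E(U(a)|U^m)\Big)=\lambda'(a)\Big(E(U^+|U(a))-E(U^+|U^m)\Big).
\]
Both $\lambda(a)$ and $E(U^+|U(a))$ are strictly increasing. So the flux $q-\lambda E$ is positive, except at $U(a)=U^m$, where it vanishes. In particular the flux through $\Gamma_n^+$ is outgoing, up to $o(1)$. Symmetrically, if the $1$-wave is a shock, the flux of the state $U^-$ through the line $x=-c(U^-)t$ is strictly outgoing. This is the case $a=0$.

We integrate~\eqref{E:rel} between two curves. On the left we take the line $x=-c(U^-)t$ if the $1$-wave is a shock, and $x=-\Lambda t$ otherwise. On the right we take $\Gamma^+$ if the $2$-wave is a shock, and $x=\Lambda t$ otherwise. The integral of $E(V|\tilde U)$ vanishes at $t=0$ and is nonincreasing. It would be strictly decreasing if there were a $1$-shock, so there is none. Therefore $r^m=R>r^+$, the $2$-wave is a shock, and $V=\tilde U$ on the left of $\Gamma^+$.

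\step{3) The two paths merge.} By Lemma~\ref{L:unif}, $U_n\to U^m$ locally uniformly on $\{t>0,\ 0\le x<\Gamma_n^+\}$, up to $\Gamma_n^+$. In this set $\Gamma_n$ has speed $c(U^m)+o(1)$, which exceeds the speed of the shock. So it merges with $\Gamma_n^+$ within a time $o(1)$. From then on the state on its left has $r\to R$, so that $y_n=\Gamma_n$. The diagonal sequence was arbitrary, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:inner} in case (B)]
Fix a small $\vartheta>0$, and let $t_1$ be deep and $0\le t-t_1\le2\vartheta|t_1|$. By accessibility,
\[
y_n(t)\ge y_n(t_1)-\Lambda(t-t_1)-o(|t_1|).
\]
If $y_n(t_1)\le\frac74c_0|t_1|$, Lemma~\ref{L:front} gives the better bound
\[
y_n(t)\ge y_n(t_1)+c_*(t-t_1)-o(|t_1|).
\]
In this case it also shows that the forward path from $(t_1,y_n(t_1))$ passes through $(t,y_n(t))$ for some such $t$ with $t-t_1\ge\vartheta|t_1|$.

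Suppose that $y_n\ge0$ at some deep time. By the two inequalities, after a bounded number of scales $y_n(t)$ stays above $\frac54c_0|t|$. Then the deficit tends to zero on $\{\xi\le x\le c_0|t|\}$, and we are done.

Otherwise $y_n<0$ throughout a refinement. Then a single forward path $\Gamma_n$ meets the graph of $y_n$ at every scale, and it stays in $\{x<0\}$ at deep times. A backward characteristic from any point on its right enters $\{x\le2c_0|t|\}$ within a bounded number of scales. So $r<R-\delta_2$ on the right of $\Gamma_n$. By~\eqref{E:min}, this part of $\Omega_n$ has no active scale on a refinement. By Lemma~\ref{L:tame}, on a further refinement the right trace along $\Gamma_n$ has total variation $o(1)$. Let $U^+$ be its limit.

Consider any limit $V$ at a deep time. By Lemma~\ref{L:front} the sequence is flat between $\xi$ and $\Gamma$, away from $\Gamma$. The trace of $V$ on the left of $\Gamma$ has $r=R$, and is joined to $U^+$ by a discontinuity of positive speed. These conditions determine it, so $V$ is constant on the left of $\Gamma$, up to $\xi$. By Lemma~\ref{L:unif}(2) there is no strong $1$-front near $\Gamma_n$ either.
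\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T:active}]
Apply Proposition~\ref{P:inner} to the minimal counterexample, and then its mirror image, which involves a $1$-characteristic $\zeta$. On a refinement, the domain between $\xi$ and $\zeta$ has no active scale. By Lemma~\ref{L:tame} and a further refinement, the fronts which cross $\xi$ or $\zeta$ have total strength $o(1)$.

There are still active scales in $\Omega_n$. By symmetry we may assume that, after rescaling at a deep time, strong $1$-fronts pass through points $P_n\in\Omega_n$ on the left of $\xi$. We may also assume that $P_n\to P=(\bar t,\bar x)\ne0$, where $\bar t\le0$.

The state along $\xi$ tends to a constant $\bar U$ with $\bar r=R$. So in the limit $\xi$ is the ray $x=\bar ct$, and it carries $\bar U$. Lemma~\ref{L:line} gives $A\le0$. In the limit domain $A_x\le0$, hence $A\ge0$ on the left of $\xi$. Thus $A=0$ and $V=\bar U$ in that part of the domain.

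In particular $A$ vanishes on the horizontal segment from $P$ to $\xi$. By~\eqref{E:A} it vanishes on the whole strip between $\xi$ and the backward ray $\ell$ of speed $\bar c$ from $P$. So $\ell$ carries $\bar U$. By Lemma~\ref{L:line}, the blow-ups of $V$ at interior points of $\ell$ and of $\xi$ equal $\bar U$.

Fix $t_0<\bar t$, and let $\Gamma_n^L$ be the left boundary of $\Omega_n$. We define a barrier $\Gamma_n$ as follows. If $\lim\Gamma_n^L(t_0)\ge\ell(t_0)$, let $\Gamma_n=\Gamma_n^L$. Otherwise choose a point strictly between $\lim\Gamma_n^L(t_0)$ and $\ell(t_0)$, and let $\Gamma_n$ be the forward $2$-path from it.

In both cases, \eqref{E:reg} shows that $U_n\to\bar U$ uniformly on the segment between $\Gamma_n$ and $\xi$ at time $t_0$. By Lemma~\ref{L:weak} the total variation on this segment is bounded. Apply Lemma~\ref{L:stab} to the region between $\Gamma_n$ and $\xi$ after $t_0$, cut along the line of speed $-\Lambda$ through the point $P/2$. We find that $U_n\to\bar U$ uniformly there.

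This region contains $P_n$. That is clear in the first case. In the second one, $r\le R+o(1)$ on the left of $\Gamma_n$ until it merges with $\Gamma_n^L$. Until then it carries only fronts of strength $o(1)$ and has speed $\bar c+o(1)$, so it stays on the left of $\ell$.

Hence there is no strong front at $P_n$. This contradiction shows that there is no counterexample.
\end{proof}

\appendix
\section{Table of notations}

\begin{tabbing}
\hspace*{.5cm}\=\hspace*{3.2cm}\=\kill
\>$r,s$; $c$\>Riemann invariants; sound speed\\
\>$c_*,c_0,\Lambda$\>Bounds on the speeds, Section~\ref{S:prel}\\
\>$\alpha,\beta$; $D$\>Sizes of $2$-waves and $1$-waves; jump of the other invariant,~\eqref{E:D}\\
\>$Q(P,\rho)$, $Q_k$\>Backward boxes, Section~\ref{S:arg}\\
\>$a_i,B_i,M_i$\>Largest strength, born strength and mass of the $i$-fronts in a region\\
\>$\xi,\zeta$; $\Gamma$\>Backward characteristics; forward paths and barriers\\
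\>$A$\>The potential in~\eqref{E:A}\\
\>$\eta_0,\eta_1,\Phi$\>Entropies adapted to a level of $r$, and the width in Lemma~\ref{L:level}\\
\>$\delta_0,\delta_*,\delta_1,\delta_2$\>Thresholds for strong fronts,~\eqref{E:etas},~\eqref{E:H} and high characteristics\\
\>$R,S$; $\mathcal S_\theta$\>Levels of the minimal counterexample; sectors next to $\xi$, Section~\ref{Ss:min}
\end{tabbing}

\end{document}
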